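\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Maximal functions associated with dilations of manifolds of arbitrary dimension and codimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
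We prove $L^p$-estimates for the maximal function over the dilates of a smooth manifold of finite type in $\R^n$, of any dimension and codimension. The range is $p>\max\{2,h\}$, where $h$ is computed from the homogeneous polynomials that arise by blowing up hyperplane sections. For every translation-dilation invariant manifold with $h\ge2$ this range is sharp, also for a two-parameter family of nonisotropic dilation groups, and $1/h$ is the order of Fourier decay. Thus the relation between Fourier decay and maximal bounds, conjectured for hypersurfaces by Stein and by Iosevich and Sawyer, holds for all these manifolds. For general manifolds we prove it under a scale invariant form of the hypothesis; the conjecture itself remains open. Special cases are the recent helical maximal theorem, of which we obtain a short proof, and the sharp range $p>m/2$ for nondegenerate holomorphic curves in $\C^m$, $m\ge4$.
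\end{abstract}

\tableofcontents

\section{Introduction.}

In 1976 Stein \cite{St} proved that the spherical maximal function is bounded on $L^p(\R^n)$ for $p>n/(n-1)$ if $n\ge3$. Bourgain \cite{B} settled the planar case, and Mockenhaupt, Seeger and Sogge \cite{MSS} derived his theorem from a local smoothing estimate. To replace the sphere by a general manifold, let $\Omega\subset\R^r$ be open, let $\gamma:\Omega\to\R^n$ be smooth and $\eta\in C_0^\infty(\Omega)$, and put
\begin{equation}\label{M}
\M f(x):=\sup_{t>0}\Big|\int f(x-t\gamma(u))\eta(u)\,du\Big|.
\end{equation}
The central problem is to find the range of $p$ when the curvature is degenerate. Suppose that $\eta\ge0$ and
\begin{equation}\label{decay}
\Big|\int e^{-i\xi\cdot\gamma(u)}\eta(u)\,du\Big|\le C|\xi|^{-\beta},\qquad 0<\beta\le1/2.
\end{equation}
For hypersurfaces, Stein ($\beta=1/2$) and Iosevich and Sawyer ($\beta<1/2$) conjectured that $\M$ is then bounded for $p>1/\beta$; see \cite{IS,Oh}. This is known in the plane by Iosevich \cite{I}, in $\R^3$ by Ikromov, Kempe and M\"uller \cite{IKM}, and for $\beta=1/2$ in every dimension by S.~Oh \cite{Oh}. Nonisotropic dilations of curves and hypersurfaces were studied by Iosevich and Sawyer \cite{IS}, Marletta and Ricci \cite{MR} and Li \cite{Li}, among others.

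The same question makes sense in any codimension. For nondegenerate curves in $\R^n$ it predicts the range $p>n$. After the work of Pramanik and Seeger \cite{PS}, this was proved for $n=3$ by Ko, Lee and Oh \cite{KLO} and by Beltran, Guo, Hickman and Seeger \cite{BGHS}, and for $n=4$ by Gan, Maldague and Oh \cite{GMO}. Following progress by Oh and Woo \cite{OW}, Gan, Oh and Shin \cite{GOS} have just proved it for all $n$. Between curves and hypersurfaces much less is known; see Ham and Ko \cite{HK} for surfaces in $\R^4$. Here we treat all dimensions and codimensions together.

\subsection{Outline of the problem and statement of main theorems for manifolds of finite type.}

Let $K\subset\Omega$ be compact. We say that $\gamma$ has \emph{type at most $m$} on $K$ if the vectors $\partial^\alpha\gamma(u)$, $1\le|\alpha|\le m$, span $\R^n$ for every $u\in K$. For a curve the type governs the problem. For $r\ge2$ it does not, because a hyperplane with high contact at one point may stay close to the manifold only on a very small set. The codimension of the contact has to be taken into account.

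Let $Q\ne0$ be a homogeneous polynomial of degree $j$ on $\R^r$, and let $W$ be a linear subspace. We write $\deg_WQ$ for the largest $J$ such that $\partial_e^JQ\not\equiv0$ for some $e\in W$. Then $\ord_WQ:=j-\deg_WQ$ is the order of vanishing of $Q$ along $W$.

\begin{dfn}
A homogeneous polynomial $Q\neq0$ of degree $j\ge1$ is a \emph{tangent form} of $\gamma$ on $K$ if there are affine functions $\ell_k$ on $\R^n$, points $u_k\in K$ and numbers $\rho_k\to0^+$ such that
\[
\ell_k(\gamma(u_k+\rho_kv))\to Q(v)\qquad\text{uniformly for }v\in[-1,1]^r.
\]
We put
\[
h:=\sup\Big\{\frac{\ord_WQ}{\codim W}:\ Q\text{ a tangent form},\ W\subsetneq\R^r\text{ a linear subspace}\Big\}.
\]
\end{dfn}

If the type is at most $m$, then by Taylor's formula all tangent forms have degree at most $m$, so that $h\le m$.

\begin{thm}\label{main}
If $\gamma$ is of finite type on $K=\supp\eta$, then $\M$ is bounded on $L^p(\R^n)$ for $p>\max\{2,h\}$.
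\end{thm}

For nondegenerate curves $h\le n$, so Theorem \ref{main} contains the theorem of \cite{GOS}.

The decay \eqref{decay} implies that $\gamma$ spends measure $O(\e^\beta)$ in any slab of width $\e$. If this is required on every ball, one obtains the $(C,\beta)$-good condition of Kleinbock and Margulis \cite{KM}. Under this condition we obtain the conjectured range.

\begin{thm}\label{good}
Let $\gamma$ be of finite type on $\supp\eta$, and let $0<\beta\le1/2$. Assume that for all balls $B\subset\Omega$, all affine functions $\ell$ and all $\e>0$,
\[
\big|\{u\in B:|\ell(\gamma(u))|<\e\sup\nolimits_B|\ell\circ\gamma|\}\big|\le C\e^\beta|B|.
\]
Then $\M$ is bounded on $L^p(\R^n)$ for $p>1/\beta$.
\end{thm}

\begin{thm}\label{holo}
Let $m\ge4$, let $\Omega\subset\C$, and let $\gamma:\Omega\to\C^m$ be holomorphic with $\det(\gamma',\dots,\gamma^{(m)})\ne0$ everywhere. Let $0\le\eta\not\equiv0$ and $p>1$. Then $\M$ is bounded on $L^p(\R^{2m})$ if and only if $p>m/2$.
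\end{thm}

\begin{rem}
We do not prove the conjecture of Stein, Iosevich and Sawyer itself, and Theorem \ref{main} is not sharp for every manifold. The number $h$ sees only isotropic blow-ups. For the surface $(u_1,u_2,1+u_1^4+u_2^6)$ near the origin we have $h=4$, whereas the critical exponent is $12/5$ by \cite{IKM}.
\end{rem}

\subsection{Outline of the problem and statement of main theorems for translation-dilation invariant manifolds.}

Let $\gamma_1,\dots,\gamma_n$ be linearly independent homogeneous polynomials on $\R^r$ of degrees $d_i\ge1$. The manifold $\gamma=(\gamma_1,\dots,\gamma_n)$ is \emph{translation-dilation invariant} if $\mathcal V:=\operatorname{span}\{1,\gamma_1,\dots,\gamma_n\}$ is closed under differentiation. These manifolds are the analogues of the moment curve in several variables. Their tangent forms are exactly the nonconstant homogeneous elements of $\mathcal V$, so $h$ depends only on $\mathcal V$. Consider the dilations
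\[
\delta_t(x)=(t^{a+bd_1}x_1,\dots,t^{a+bd_n}x_n),\qquad a+bd_i>0.
\]
For $b=0$ they are isotropic. For the parabola they are all the diagonal dilations. We exclude the case $a=0$, in which the manifold is invariant.

\begin{thm}\label{tdi}
Let $\gamma$ be translation-dilation invariant, $a\ne0$ and $0\le\eta\not\equiv0$. Then
\[
f\mapsto\sup_{t>0}\Big|\int f(x-\delta_t\gamma(u))\eta(u)\,du\Big|
\]
is bounded on $L^p(\R^n)$ for $p>\max\{2,h\}$, and unbounded for $1<p\le h$.
\end{thm}

\begin{cor}\label{tdicor}
Let $\gamma$ be translation-dilation invariant and $0\le\eta\not\equiv0$. Then \eqref{decay} holds for $\beta<\min\{1/2,1/h\}$ and fails for $\beta>1/h$. In particular, \eqref{decay} implies that $\M$ is bounded on $L^p$ for $p>1/\beta$.
\end{cor}

\begin{ex}\label{exs}
Let $r\ge2$. If $\mathcal V$ consists of the harmonic polynomials of degree at most $m$, where $m\ge4$, the sharp range is $p>m/2$. If $\mathcal V$ consists of the polynomials of degree at most $m$ in $u_1,\dots,u_r,|u|^2$, where $m\ge2$, the sharp range is $p>m$. In both cases the critical exponent is half the type.
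\end{ex}

\subsection{Organization of the article.}

In Section 2 we reduce all the theorems to two statements. One bounds the measure of the set where a phase is stationary. The other, Theorem \ref{tube}, is an $L^{q+1}$-estimate for averages along tubes, where $q=\max\{2,h\}$. As in \cite{KLO,GOS}, the supremum in $t$ is encoded by an $n$-dimensional measure on $\R^{n+1}$.

In Section 3 we prove a decoupling inequality for a model, the set of translates of one homogeneous polynomial. We use the broad--narrow method of Bourgain and Guth \cite{BG} and the multilinear induction of \cite{BCT,G}. Subvarieties are treated in the spirit of Guo and Zorin-Kranich \cite{GZ}. The new point is Lemma \ref{generic}, which verifies the required Brascamp--Lieb condition directly from the numbers $\deg_WQ$. The sharp decoupling theorem for curves is not needed.

In Section 4 we pass to general manifolds by an iteration of Pramanik--Seeger type \cite{PS}. We carry a weight through the iteration, which gives a form of the refined decoupling of \cite{GIOW}. Refined decoupling was combined with a positive Kakeya-type estimate in \cite{GOS}, by induction on an integer exponent. In our argument the weight is controlled by the very operator under study, so the estimate improves itself, somewhat as in \cite{NSW}. This allows non-integer exponents. The Appendix contains the necessary condition.

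\textbf{Conventions.} $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\gamma,K,\eta$, the exponents and $\e$, but not on the frequency or on the functions being estimated. $A\approx B$ means $A\lesssim B\lesssim A$. In $\lambda^{C\e}$ the constant $C$ is independent of $\e$. The \emph{spectrum} of a function is the support of its Fourier transform. For dyadic $\lambda$, $f_\lambda$ is the Littlewood--Paley piece of $f$ with spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$.

\section{Maximal functions associated with dilations of manifolds of finite type.}

\subsection{Background and auxiliary results.}

We use the following regularized Brascamp--Lieb inequality.

\begin{thm}[Maldague \cite{Ma}]\label{BL}
Let $\pi_i$ be the orthogonal projections of $\R^d$ onto subspaces $V_i$, and let $0\le p_i\le1$, $i=1,\dots,L$. There is a constant $C$ such that for all $A\ge1$ and all nonnegative $g_i$ on $V_i$ that are constant on the cubes of a unit lattice,
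\[
\int_{|z|\le A}\prod_ig_i(\pi_iz)^{p_i}dz\le CA^{\max_V(\dim V-\sum_ip_i\dim\pi_iV)}\prod_i\Big(\int g_i\Big)^{p_i}.
\]
The maximum is taken over all subspaces $V\subset\R^d$.
\end{thm}

\begin{lem}\label{peetre}
Let $\|\cdot\|$ be a norm on $\R^d$, let $N>d$, and let $g$ have spectrum in the ball of radius $C_0$ for the dual norm. Put $g^*(z):=\sup_y|g(z-y)|(1+\|y\|)^{-N}$. Then
\[
|g|\le g^*,\qquad g^*(z+y)\le(1+\|y\|)^Ng^*(z),\qquad\|g^*\|_s\le C\|g\|_s\quad(1\le s\le\infty),
\]
where $C$ depends only on $C_0,N,d$.
\end{lem}

\begin{proof}
The first two claims are clear. By John's theorem we may assume for the third that the norm is Euclidean. Then $g=g*\varphi$ for a fixed Schwartz function $\varphi$, and so $g^*\le C|g|*(1+|\cdot|)^{-N}$.
\end{proof}

The next lemma is the usual passage from local to global maximal functions; compare \cite{Li}.

\begin{lem}\label{global}
Let $\delta_t=\operatorname{diag}(t^{a_1},\dots,t^{a_n})$ with $a_i>0$. Let $\mu$ be a finite measure of compact support and $A_tf(x)=\int f(x-\delta_ty)\,d\mu(y)$. Suppose that $p\ge2$, $c>0$, and
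\[
\big\|\sup\nolimits_{1\le t\le2}|A_tf_\lambda|\big\|_p\lesssim\lambda^{-c}\|f\|_p\qquad(\lambda\ge1).
\]
Then $f\mapsto\sup_{t>0}|A_tf|$ is bounded on $L^p$.
\end{lem}

\begin{proof}
Take $\varphi\in C_0^\infty$ equal to $1$ for $|\xi|\le2$. Let $S_k$ have multiplier $\varphi(\delta_{2^k}\xi)$, and put $\Delta_k=S_{k-1}-S_k$. Then $f=S_kf+\sum_{i\ge0}\Delta_{k-i}f$. For $2^k\le t\le2^{k+1}$, $|A_tS_kf|$ is dominated by the Hardy--Littlewood maximal function associated with $\delta_t$. The function $(\Delta_{k-i}f)\circ\delta_{2^k}$ has spectrum in $\{|\xi|\ge2^{1+i\min a_l}\}$. Hence, for some $c'>0$,
\[
\Big\|\sup_k\sup_{2^k\le t\le2^{k+1}}|A_t\Delta_{k-i}f|\Big\|_p^p\lesssim2^{-ic'}\sum_k\|\Delta_kf\|_p^p\lesssim2^{-ic'}\|f\|_p^p.
\]
The last inequality follows by interpolation between $p=2$ and $p=\infty$. Now take $p$-th roots and sum in $i$.
\end{proof}

\subsection{The proof for manifolds of finite type.}

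Let $\gamma$ have type at most $m$ on $K$, where $m\ge2$, and put $q:=\max\{2,h\}$. Let $\mathcal H_j$ be the space of homogeneous polynomials of degree $j$ on $\R^r$, with the norm $\|T\|=\sup_{[-1,1]^r}|T|$. For $\zeta=(\xi,\xi_{n+1})\in\R^{n+1}$ set
\[
P_\zeta(u):=\xi\cdot\gamma(u)+\xi_{n+1},\qquad T_j(u,\zeta)(v):=\sum_{|\alpha|=j}\partial^\alpha P_\zeta(u)\frac{v^\alpha}{\alpha!}.
\]
The map $\zeta\mapsto T_j(u,\zeta)\in\mathcal H_j$ is linear. For $j\ge1$ it depends only on $\xi$, and we also write $T_j(u,\xi)$. Uniformly for $u\in K$,
\begin{equation}\label{type}
\sum_{j=1}^m\|T_j(u,\xi)\|\approx|\xi|,\qquad\sum_{j=0}^m\|T_j(u,\zeta)\|\approx|\zeta|.
\end{equation}

Fix a nonnegative Schwartz function $\phi$ on $\R^{n+1}$, with spectrum in the unit ball, such that $\phi(x,t)\ge1$ when $|x|,|t|\le1$. Put
\[
\varphi_{u,\lambda}(x,t):=\lambda^n\phi\big(\lambda(x-t\gamma(u)),t\big).
\]
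This kernel averages over a $\lambda^{-1}$-tube in the direction $(\gamma(u),1)$. Its spectrum lies in $\{|\xi|\le\lambda,\ |P_\zeta(u)|\le1\}$. A Borel measure $\nu$ on $\R^{n+1}$ is \emph{admissible} if $\nu(B(z,\rho))\le\rho^n$ for all balls. The following two results are proved in Section 4.

\begin{thm}\label{tube}
For $\e>0$, $\lambda\ge2$, every admissible $\nu$ and every measurable family $(g_u)_{u\in K}$ of functions on $\R^{n+1}$,
\begin{equation}\label{tubeest}
\Big\|\int_Kg_u*\varphi_{u,\lambda}\,du\Big\|_{L^{q+1}(\nu)}\lesssim\lambda^\e\Big(\int_K\|g_u\|_{q+1}^{q+1}du\Big)^{\frac1{q+1}}.
\end{equation}
\end{thm}

\begin{lem}\label{stat}
Let $\e>0$ be small, $|\xi|\approx\lambda$ large, $\Lambda=\lambda^\e$ and $0<w\le1$. The set of $u\in K$ with
\begin{equation}\label{statset}
\max_{1\le j\le m}w^j\|T_j(u,\xi)\|\le2\Lambda,\qquad\max_{2\le j\le m}(2w)^j\|T_j(u,\xi)\|\ge\Lambda
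\end{equation}
has measure $\lesssim\lambda^{-1/q+C\e}$.
\end{lem}

Assuming these, we prove a local estimate.

\begin{thm}\label{local}
Let $I\subset(0,\infty)$ be a compact interval. Let $\eta$ be smooth on $\Omega\times I$ and supported in $K\times I$, and put $A_tf(x)=\int f(x-t\gamma(u))\eta(u,t)\,du$. Then for $2\le p\le q+1$, $\lambda\ge1$ and $\e>0$,
\[
\big\|\sup\nolimits_{t\in I}|A_tf_\lambda|\big\|_p\lesssim\lambda^{\frac1p-\frac1q+\e}\|f\|_p.
\]
\end{thm}

\begin{proof}
We may assume that $\lambda$ is large. Let $|\xi|\approx\lambda$ and $\Lambda=\lambda^\e$. Choose $\psi_j\in C_0^\infty(\mathcal H_j)$ with $0\le\psi_j\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For dyadic $w\le1$ put
\[
\vartheta_w:=\psi_1(wT_1(u,\xi)/\Lambda),\qquad\theta_w:=\prod_{j=2}^m\psi_j(w^jT_j(u,\xi)/\Lambda).
\]
By \eqref{type}, on $K$ the product $\vartheta_w\theta_w$ vanishes for $w=1$ and equals $1$ for $w\le1/\lambda$. Telescoping gives
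\[
1=a+\sum_wb_w,\qquad a:=\sum_w\vartheta_w(\theta_w-\theta_{2w}),\qquad b_w:=\theta_{2w}(\vartheta_w-\vartheta_{2w}),
\]
with $O(\log\lambda)$ values of $w$. For fixed $u$, each term is a product of cutoffs composed with linear maps of $\xi$. It is therefore the Fourier transform of a measure of bounded mass.

\emph{The terms $b_w$.} On the support of $b_w\eta$ we have $|\nabla_u(\xi\cdot\gamma)|\approx\Lambda/w$, and $\|T_j\|\lesssim\Lambda w^{-j}$ for $j\le m$. By \eqref{type}, $\lambda\lesssim\Lambda w^{-m}$ there. Hence $|\partial^\alpha_u(\xi\cdot\gamma)|\lesssim\Lambda w^{-|\alpha|}$ for \emph{all} $|\alpha|\ge1$, and $|\partial_u^\alpha b_w|\lesssim w^{-|\alpha|}$. Each integration by parts in $u$ gains $\Lambda^{-1}$. So the multiplier $\int e^{-it\xi\cdot\gamma}b_w\eta\,du$ and its $t$-derivative are $O(\lambda^{-M})$ for every $M$. We use Plancherel's theorem and
\begin{equation}\label{sob}
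\sup_I|G|^2\lesssim\int_I\big(|G|^2+|G||G'|\big)\,dt.
\end{equation}
The corresponding maximal operator has norm $O(\lambda^{-M})$ on $L^2$. It is uniformly bounded on $L^\infty$, and is therefore negligible on $L^p$ for $2\le p<\infty$.

\emph{The case $p=2$.} The terms of $a$ are supported in the sets \eqref{statset}. By Lemma \ref{stat} and the previous step,
\begin{equation}\label{mult}
\Big|\partial_t^i\int e^{-it\xi\cdot\gamma(u)}\eta(u,t)\,du\Big|\lesssim\lambda^{i-1/q+C\e},\qquad i=0,1.
\end{equation}
Together with \eqref{sob}, this proves the case $p=2$.

\emph{The case $p=q+1$.} Let $f_u:=a(u,D)f_\lambda$. The map $f\mapsto(f_u)_{u\in K}$ has norm $\lesssim\log\lambda$ from $L^\infty$ to $L^\infty(K\times\R^n)$. By Plancherel's theorem and Lemma \ref{stat}, it has norm $\lesssim\lambda^{-1/(2q)+C\e}$ from $L^2$ to $L^2(K\times\R^n)$. Therefore
\begin{equation}\label{fu}
\int_K\|f_u\|_{q+1}^{q+1}du\lesssim\lambda^{-1/q+C\e}\|f\|_{q+1}^{q+1}.
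\end{equation}
Let $f_u^*$ be given by Lemma \ref{peetre} for the norm $\lambda|y|$. Put $g_u(x,t):=f_u^*(x-t\gamma(u))$ if $\dist(t,I)\le1$, and $g_u:=0$ otherwise. Then $\|g_u\|_{q+1}\lesssim\|f_u\|_{q+1}$ and
\[
|f_u(x-t\gamma(u))|\lesssim g_u*\varphi_{u,\lambda}(x,t)\qquad(t\in I).
\]
For any measurable $t(x)\in I$, the image of Lebesgue measure under $x\mapsto(x,t(x))$ is a constant multiple of an admissible measure. By Theorem \ref{tube} and \eqref{fu},
\[
\Big\|\sup_{t\in I}\int_K|f_u(\cdot-t\gamma(u))|\,du\Big\|_{q+1}\lesssim\lambda^{-\frac1{q(q+1)}+C\e}\|f\|_{q+1}.
\]
Since $-\frac1{q(q+1)}=\frac1{q+1}-\frac1q$, this is the case $p=q+1$. The other cases follow by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{local} and interpolation with the trivial $L^\infty$ bound, the hypothesis of Lemma \ref{global} holds for every $q<p<\infty$.
\end{proof}

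\begin{proof}[Proof of Theorem \ref{good}]
Let $Q$ be a tangent form. Apply the hypothesis on the balls $B(u_k,\rho_k)$. Fatou's lemma gives $|\{|v|<1:|Q(v)|<\e\}|\lesssim\e^\beta$. If $\ord_WQ>0$, this measure is $\gtrsim\e^{\codim W/\ord_WQ}$. Thus $h\le1/\beta$.
\end{proof}

\subsection{The proof for translation-dilation invariant manifolds and holomorphic curves.}

\begin{proof}[Proof of Theorem \ref{tdi}]
The type is at most $\max d_i$ at every point. Since $\delta_t\gamma(u)=t^a\gamma(t^bu)$,
\begin{equation}\label{change}
\int f(x-\delta_t\gamma(u))\eta(u)\,du=\int f(x-t^a\gamma(v))\,t^{-br}\eta(t^{-b}v)\,dv.
\end{equation}
For $1\le t\le2$ this is an operator as in Theorem \ref{local}, with dilation parameter $t^a$. Lemma \ref{global} gives the positive result.

Choose $Q\in\mathcal V$ and $W$ with $\ord_WQ=h\codim W$. Choose $s$ with $\eta(s)>0$ and $Q(-s)\ne0$. Then $Q(u-s)=\ell(\gamma(u))$ for an affine function $\ell$, and $\ell(0)=Q(-s)\ne0$ because $\gamma(0)=0$. Proposition \ref{nec} gives the negative result.
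\end{proof}

\begin{proof}[Proof of Corollary \ref{tdicor}]
The decay follows from \eqref{mult}. Conversely, assume \eqref{decay}, and let $\ell$ be as in the last proof. Take a Schwartz function $\chi\ge1_{[-1,1]}$ with compact spectrum. By Fourier inversion,
\[
\e^{1/h}\lesssim\int\chi\big(\ell(\gamma(u))/\e\big)\eta(u)\,du\lesssim\e\int_{|\tau|\lesssim1/\e}|\tau|^{-\beta}d\tau\lesssim\e^\beta.
\]
So $\beta\le1/h$, and then $1/\beta\ge\max\{2,h\}$.
\end{proof}

\begin{proof}[Proof of Example \ref{exs} and Theorem \ref{holo}]
A nonzero harmonic polynomial cannot vanish to second order on a hyperplane. Hence $\ord_WQ/\codim W\le m/2$ if $Q$ is harmonic of degree at most $m$. Equality holds for $Q=\operatorname{Re}(u_1+iu_2)^m$.

In the second example, every $Q\in\mathcal V$ has degree at most $m$ on each complex line whose direction $e$ satisfies $e\cdot e=0$. Such directions span $\C^r$. So $Q$ vanishes to order at most $m$ on a hyperplane, and to order at most $2m$ on any subspace. Since $u_1^m\in\mathcal V$, we get $h=m$.

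The holomorphic curve in Theorem \ref{holo} has type at most $m$, and its tangent forms are harmonic. So $h\le m/2$. The complex affine function
\[
\ell_s(y)=\det\big(y-\gamma(s),\gamma'(s),\dots,\gamma^{(m-1)}(s)\big)
\]
satisfies $\ell_s(\gamma(u))=O(|u-s|^m)$. Up to sign, $\ell_s(0)$ is the Wronskian of the components of $\gamma$. These are linearly independent on every disc, so $\ell_s(0)\ne0$ for some $s$ with $\eta(s)>0$. Apply Proposition \ref{nec} to $\operatorname{Re}(\ell_s/\ell_s(0))$ and $W=\{0\}$.
\end{proof}

\section{A translation-invariant model.}

In this section $Q\ne0$ is a fixed homogeneous polynomial of degree $j\ge1$ on $\R^r$, and $q\ge1$. Let $\mathcal P$ be the space of polynomials of degree at most $j$, with the inner product of $L^2([0,1]^r)$, and let $d=\dim\mathcal P$. Put
\[
\Phi(s):=Q(\cdot-s)\in\mathcal P,\qquad\kappa:=\max_W\Big(\dim W-\frac{\deg_WQ}q\Big).
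\]
The maximum is over all linear subspaces $W\subset\R^r$, so $\kappa\ge0$.

For a set $S$ and dyadic $\delta\le1$, let $\D(S,\delta)$ be the family of closed dyadic cubes of side $\delta$ in $[0,1]^r$ that meet $S$. Let $D(S,\delta,\omega)$ be the least constant in
\[
\Big\|\sum_{\theta\in\D(S,\delta)}F_\theta\Big\|_{2q}^2\le D(S,\delta,\omega)\sum_{\theta\in\D(S,\delta)}\|F_\theta\|_{2q}^2,
\]
where the $F_\theta$ are Schwartz functions on $\mathcal P$ with spectrum within $\omega$ of $\Phi(\theta)$. Put $D(S,\delta):=\lim_{\omega\to0}D(S,\delta,\omega)$. Clearly $D(S,\delta)\le\delta^{-r}$.

\begin{thm}\label{model}
For every $\e>0$ we have $D([0,1]^r,\delta)\le C_{Q,q,\e}\,\delta^{-\kappa-\e}$.
\end{thm}

\subsection{Reductions.}

If $\sigma=b+\rho[0,1]^r$, the linear map $P\mapsto\rho^{-j}P(b+\rho\,\cdot)$ sends $\Phi(b+\rho s)$ to $\Phi(s)$. Hence, with $S_\sigma:=\rho^{-1}(S\cap\sigma-b)$,
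\begin{equation}\label{resc}
D(S,\rho\delta)\le D(S,\rho)\max_{\sigma\in\D(S,\rho)}D(S_\sigma,\delta).
\end{equation}
We also use the following semicontinuity: if $S$ is compact, $\rho$ is fixed and $S'$ lies in a small enough neighborhood of $S$, then $\D(S',\rho)\subset\D(S,\rho)$.

Let $W_0:=\{e:\partial_eQ=0\}$. We may assume that $W_0=\{0\}$. Indeed, write $Q=Q_1\circ\pi$, where $\pi$ is a linear surjection with kernel $W_0$. Taking preimages of subspaces shows that $\kappa(Q)\ge\dim W_0+\kappa(Q_1)$. Each set $\pi(\theta)$ lies in a cube of side $C\delta$ from one of boundedly many translated grids. Each such cube contains $O(\delta^{-\dim W_0})$ of the sets $\pi(\theta)$. Translations in $s$ act linearly on $\mathcal P$, so the theorem for $Q_1$ applies to all these grids. It implies the theorem for $Q$ by Fubini's theorem and the Cauchy--Schwarz inequality.

The component of degree $j-1$ of $\Phi(s)-\Phi(s')$ is $-\partial_{s-s'}Q$. So from now on $\Phi$ is an immersion, and
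\begin{equation}\label{bilip}
|\Phi(s)-\Phi(s')|\approx|s-s'|\qquad\text{on }[0,1]^r.
\end{equation}

Let $\mathcal A_k$ be the family of sets $W\cap[0,1]^r$, indexed by the compact space of affine $k$-planes $W$ that meet $[0,1]^r$. Let $\Z_{k,\Delta}$ be the family of nonempty compact sets $S\subset[0,1]^r$ with the following property: for any $k+1$ of the coordinates, some nonzero polynomial of degree at most $\Delta$ in these coordinates vanishes on $S$. This family is compact in the Hausdorff metric. Both families are stable under $S\mapsto S_\sigma$. We prove by induction on $k$ the statements
\begin{align*}
(A_k)&\qquad\sup\nolimits_{S\in\mathcal A_k}D(S,\delta)\lesssim\delta^{-\kappa-\e}\quad\text{for all }\e>0,\\
(Z_k)&\qquad\sup\nolimits_{S\in\Z_{k,\Delta}}D(S,\delta)\lesssim\delta^{-\kappa-\e}\quad\text{for all }\e>0\text{ and all }\Delta.
\end{align*}
The theorem is $(A_r)$. The statement $(Z_0)$ is trivial, since the sets involved have at most $\Delta^r$ points.

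\begin{lem}\label{iter}
Let $\bar D(\delta)$ be the supremum of $D(S,\delta)$ over one of these families. Suppose that every member has a neighborhood on which
\begin{equation}\label{onestep}
D(S,\delta)\le\frac14\sum_{i=1,2}\rho_i^{-\kappa-\e}\bar D(\delta/\rho_i)+C\delta^{-\kappa-\e}\qquad(\delta\le\rho_1,\rho_2),
\end{equation}
where $C$ and the dyadic numbers $\rho_1,\rho_2<1$ depend on the neighborhood. Then $\bar D(\delta)\lesssim\delta^{-\kappa-\e}$.
\end{lem}

\begin{proof}
Finitely many neighborhoods cover the family. So the finite quantity $Y(\delta)=\sup_{\delta'\ge\delta}(\delta')^{\kappa+\e}\bar D(\delta')$ satisfies $Y(\delta)\le\frac12Y(\delta)+C'$.
\end{proof}

\subsection{Transversality and the multilinear estimate.}

Fix $\e>0$ and an affine $k$-plane $W$, $k\ge1$. For $s\in W$ let $V_s\subset\mathcal P$ be the tangent space of $\Phi(W)$ at $\Phi(s)$. It has dimension $k$.

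\begin{lem}\label{generic}
Let $X\subset\mathcal P$ be a subspace. There is a nonzero polynomial on $W$, of degree at most $kj$, outside whose zero set
\[
q\dim(X\cap V_s)\le\dim X+q\kappa.
\]
\end{lem}

\begin{proof}
Let $G:W\to\mathcal P/X$ be induced by $\Phi$. The kernel of $dG_s$ has dimension $\dim(X\cap V_s)$. This dimension takes its minimal value $k'$ outside the zero set of a minor of $dG$. Let $s_0$ be a point outside this zero set.

By the constant rank theorem, the fibre of $G$ through $s_0$ is locally a manifold of dimension $k'$. Let $W'$ be its tangent space at $s_0$, and put $J=\deg_{W'}Q$. Choose $e\in W'$ with $\partial_e^JQ\neq0$, and a smooth curve $s(\tau)$ in the fibre with $s(0)=s_0$ and $s'(0)=e$. The vectors
\[
\frac{d^i}{d\tau^i}\Phi(s(\tau))\Big|_{\tau=0},\qquad i=1,\dots,J,
\]
belong to $X$. As a polynomial in $v-s_0$, the $i$-th vector equals $(-1)^i\partial_e^iQ$ plus terms of degree greater than $j-i$. So these vectors are linearly independent. Thus $\dim X\ge J\ge q(k'-\kappa)$.
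\end{proof}

Choose $\Delta\ge kj$ so large that
\[
L:=\binom{\Delta+k}k\ge q,\qquad\binom{\Delta-kj+k}k\ge\Big(1-\frac\e{2k}\Big)L.
\]
We call $(s_1,\dots,s_L)\in(W\cap[0,1]^r)^L$ \emph{transversal} if
\begin{equation}\label{trans}
\frac qL\sum_{i=1}^L\dim(X\cap V_{s_i})-\dim X\le q\Big(\kappa+\frac\e2\Big)\quad\text{for all subspaces }X\subset\mathcal P.
\end{equation}

\begin{lem}\label{dich}
A nonempty compact set $S\subset W\cap[0,1]^r$ either belongs to $\Z_{k-1,\Delta}$ or contains a transversal tuple.
\end{lem}

\begin{proof}
Suppose that a nonzero polynomial of degree at most $\Delta$ on $W$ vanishes on $S$. Any $k$ of the coordinates either parametrize $W$ or satisfy an affine relation on $W$. Hence $S\in\Z_{k-1,\Delta}$.

Otherwise $S$ contains $L$ points $s_i$ at which evaluation is injective on the polynomials of degree at most $\Delta$ on $W$. Given $X$, let $g$ be the polynomial from Lemma \ref{generic}. Evaluation is injective on the multiples of $g$ of degree at most $\Delta$. So $g(s_i)\ne0$ for at least $\binom{\Delta-kj+k}k$ indices $i$. For the other indices we use $\dim(X\cap V_{s_i})\le k$, and \eqref{trans} follows.
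\end{proof}

Let $\chi\ge0$ be a Schwartz function on $\mathcal P\cong\R^d$, positive on $[-1,1]^d$ and with spectrum in the unit ball. Fix $M>dL/q$, and put
\[
\chi_R=R^{-d}\chi(\cdot/R),\qquad w_R=R^{-d}(1+|\cdot|/R)^{-M}.
\]
For functions $F_1,\dots,F_L$ define
\[
E_{i,R}:=|F_i|^2*\chi_R,\qquad\mathcal I(R):=\sup_{y_1,\dots,y_L}\int\prod_{i=1}^LE_{i,R}(z-y_i)^{q/L}dz.
\]
We have $w_R\lesssim\sum_{l\in\mathbb Z^d}(1+|l|)^{-M}\chi_R(\cdot-Rl)$. Since $q/L\le1$ and $Mq/L>d$, it follows that
\begin{equation}\label{tails}
\int\prod_i(|F_i|^2*w_R)(z-y_i)^{q/L}dz\lesssim\mathcal I(R).
\end{equation}

\begin{lem}\label{broad}
Let $(s_i)$ be transversal. There are balls $U_i$ centered at $s_i$ and a neighborhood of $W$ with the following property. Let $W'$ be a $k$-plane in this neighborhood, and let $\omega\le\delta$. For $\theta\in\D(W',\delta)$ let $F_\theta$ have spectrum within $\omega$ of $\Phi(\theta)$. If each $F_i$ is a sum of some of the $F_\theta$ with $\theta\subset U_i$, then
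\[
\mathcal I(1)\lesssim\delta^{-q(\kappa+\e)}\Big(\sum_\theta\|F_\theta\|_{2q}^2\Big)^q.
\]
\end{lem}

\begin{proof}
Write $V_i=V_{s_i}$, and let $\pi_i$ be the orthogonal projection onto $V_i$. Let $A$ be a large constant. By \eqref{bilip}, we can choose the $U_i$ and the neighborhood of $W$ so that any two points $\zeta,\zeta'$ in the spectrum of $F_i$ satisfy
\[
\dist(\zeta-\zeta',V_i)\le|\zeta-\zeta'|/A+C\delta.
\]
Let $1\le R\le(CA\delta)^{-1}$. Then $E_{i,R}$ has spectrum in
\[
\{|\zeta|\le1/R,\ \dist(\zeta,V_i)\le2/(AR)\}.
\]
So it is reproduced by a kernel adapted to the dual box. For $|z-z_0|\le AR$ this gives $E_{i,R}(z)\lesssim g_i(\pi_iz)$, where
\[
g_i(v):=R^{-k}(AR)^{k-d}\int E_{i,R}(y)\Big(1+\frac{|v-\pi_iy|}R\Big)^{-M}\Big(1+\frac{|z_0-y|}{AR}\Big)^{-M}dy.
\]
Here and up to \eqref{step}, constants are independent of $A$. The function $g_i$ is comparable to a constant on each cube of side $R$, and
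\[
R^{-k}\int_{V_i}g_i\lesssim A^k(|F_i|^2*w_{AR})(z_0).
\]
Apply Theorem \ref{BL} at scale $R$, with $p_i=q/L$. If $X=V^\perp$, then $\dim\pi_iV=k-\dim(X\cap V_i)$. Therefore \eqref{trans} yields
\[
(AR)^{-d}\int_{|z-z_0|\le AR}\prod_iE_{i,R}^{q/L}\,dz\lesssim A^{q(\kappa+\e/2)}\prod_i(|F_i|^2*w_{AR})(z_0)^{q/L}.
\]
The same holds for arbitrary translates of the $F_i$. Integrating in $z_0$ and using \eqref{tails}, we obtain
\begin{equation}\label{step}
\mathcal I(R)\le C_0A^{q(\kappa+\e/2)}\mathcal I(AR).
\end{equation}
Fix $A$ with $C_0\le A^{q\e/2}$, and iterate \eqref{step} until $R\approx1/\delta$. For this $R$, by \eqref{bilip}, $(F_\theta\overline{F_{\theta'}})*\chi_R=0$ unless $\dist(\theta,\theta')\lesssim\delta$. Hence $E_{i,R}\lesssim\sum_\theta|F_\theta|^2*\chi_R$. By H\"older's and Minkowski's inequalities, $\mathcal I(R)\lesssim(\sum_\theta\|F_\theta\|_{2q}^2)^q$.
\end{proof}

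\subsection{The proof of Theorem \ref{model}.}

\emph{Step 1: $(Z_{k-1})$ implies $(A_k)$.} We verify \eqref{onestep} near a plane $W$. Let $\Delta$ be as above. By $(Z_{k-1})$ we can choose $\rho_1$ and then $\omega_1$ such that
\[
D_1:=\sup_{S\in\Z_{k-1,\Delta}}D(S,\rho_1,\omega_1)\le\frac1{12}\rho_1^{-\kappa-\e}.
\]
A single $\omega_1$ suffices, because there are only finitely many families of cubes of side $\rho_1$.

Next we choose a dyadic $\rho_2\le\rho_1$ with $3\le\frac14\rho_2^{-\kappa-\e}$, a neighborhood of $W$, and finitely many transversal tuples, so that the following holds. For $W'$ in the neighborhood, every nonempty family $\mathcal S\subset\D(W',\rho_2)$ is of one of two kinds.
\begin{itemize}
\item[(i)] The ancestors of side $\rho_1$ of its cubes all meet one set in $\Z_{k-1,\Delta}$.
\item[(ii)] It contains cubes $\tau_i\subset U_i$, $i=1,\dots,L$, for one of the tuples.
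\end{itemize}
Such a choice exists by compactness. Indeed, when $\rho_2\to0$ and $W'\to W$, the union of $\mathcal S$ approaches the compact space of nonempty compact subsets of $W\cap[0,1]^r$. By Lemma \ref{dich} and semicontinuity, each point of this space has a neighborhood in which (i) holds, or (ii) holds with a fixed tuple.

Now let $\delta\le\rho_2$, let $\omega$ be small, and let $F=\sum_{\theta\in\D(W',\delta)}F_\theta$. For cubes $\sigma$ of side $\rho_1$ and $\tau$ of side $\rho_2$, let $F_\sigma$ and $F_\tau$ be the partial sums. Take a Schwartz function $\psi$ with $\|\psi\|_{2q}=1$ and spectrum in $B(0,\omega_1/2)$. Put
\[
\psi_z=\psi(\cdot-z),\qquad a_\tau(z)=\|F_\tau\psi_z\|_{2q},\qquad a(z)=\max_\tau a_\tau(z).
\]
Apply the dichotomy to $\mathcal S=\{\tau:a_\tau(z)\ge\rho_2^ra(z)\}$. The cubes outside $\mathcal S$ contribute at most $a(z)$ in total. So in case (i),
\[
\|F\psi_z\|_{2q}\le\Big(D_1\sum_\sigma\|F_\sigma\psi_z\|_{2q}^2\Big)^{1/2}+a(z).
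\]
In case (ii),
\[
\|F\psi_z\|_{2q}\le\rho_2^{-2r}\prod_ia_{\tau_i}(z)^{1/L}.
\]
Since $F_\tau$ has bounded spectrum, $a_\tau^2\lesssim|F_\tau|^2*w_1$. Thus \eqref{tails} and Lemma \ref{broad} apply to each of the boundedly many products in case (ii). Taking $L^{2q}$ norms in $z$, we get
\[
\|F\|_{2q}^2\le3D_1\sum_\sigma\|F_\sigma\|_{2q}^2+3\sum_\tau\|F_\tau\|_{2q}^2+C\delta^{-\kappa-\e}\sum_\theta\|F_\theta\|_{2q}^2.
\]
Rescale $\sigma$ and $\tau$ as in \eqref{resc}, and let $\omega\to0$. This gives \eqref{onestep}.

\emph{Step 2: $(Z_{k-1})$ and $(A_k)$ imply $(Z_k)$.} Let $S\in\Z_{k,\Delta}$. Then $S$ lies in a real algebraic set $Z$ of dimension at most $k$. There is an algebraic subset $Z'$ of dimension less than $k$ such that $Z\setminus Z'$ is a smooth $k$-dimensional submanifold or is empty \cite[Section 3.3]{BCR}. The set $Z'\cap[0,1]^r$ is empty or belongs to some $\Z_{k-1,\Delta'}$. So we can choose $\rho_1$ with $D(Z',\rho_1)\le\frac18\rho_1^{-\kappa-\e}$. Let $U$ be the interior, relative to $[0,1]^r$, of the union of the cubes in $\D(Z',\rho_1)$. Then $S_1:=S\setminus U$ is a compact subset of the manifold $Z\setminus Z'$.

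By $(A_k)$, choose $\rho_*<1$ such that $D(W,\rho_*)\le\rho_*^{-\kappa-\e/2}$ for all $k$-planes $W$. As the side of $\sigma$ tends to zero, $(S_1)_\sigma$ lies within distance $o(1)$ of a $k$-plane, uniformly in $\sigma$. By compactness and semicontinuity, $D((S_1)_\sigma,\rho_*)\le\rho_*^{-\kappa-\e/2}$ for all small $\sigma$. Iterating \eqref{resc} gives $D(S_1,\rho)\lesssim\rho^{-\kappa-\e/2}$. So we can choose $\rho_2$ with $D(S_1,\rho_2)\le\frac18\rho_2^{-\kappa-\e}$.

Let $S'$ be close to $S$ and $\delta\le\rho_1,\rho_2$. Every cube in $\D(S',\delta)$ has an ancestor in $\D(Z',\rho_1)$ or in $\D(S_1,\rho_2)$. Split the sum into these two parts and rescale. This gives \eqref{onestep} with $C=0$, and completes the induction. \qed

\section{More general manifolds.}

In this section we prove Lemma \ref{stat} and Theorem \ref{tube}. We return to the notation of Section 2.2 and fix $\e>0$.

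\subsection{Classes of frequencies and their scales.}

Let $\mathcal Q_j$ be the set of tangent forms of degree $j$ and norm $1$. It is compact, by a diagonal argument. For $Q\in\mathcal Q_j$ and every subspace $W$ we have $\ord_WQ\le q\codim W$. This says precisely that
\[
\kappa(Q)\le r-j/q.
\]
Let $C_*$ be the constant in \eqref{Cstar} below, which depends only on $n,r,m,q$. For each $Q\in\mathcal Q_j$ choose a small dyadic $\delta$, and then $\omega\in(0,1)$, such that, with
\[
\Xi:=\delta^{-r+j/q-\e},
\]
the following hold.
\begin{itemize}
\item[(a)] $C_*D([0,1]^r,\delta,\omega)^q\le\Xi^q$.
\item[(b)] Let $j\ge2$ and $S\subset[0,1]^r$. If $\Phi(s)-\Phi(s')$ is within $\omega$ of a constant for all $s,s'\in S$, then $S$ meets at most $\Xi$ dyadic cubes of side $\delta$.
\end{itemize}
Here (a) comes from Theorem \ref{model}. In (b), the component of degree $j-1\ge1$ shows that $\|\partial_{s-s'}Q\|\lesssim\omega$. For small $\omega$, the set $S$ therefore lies within $\delta$ of a translate of $W_0=\{e:\partial_eQ=0\}$, and $\dim W_0\le\kappa(Q)$.

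Finitely many of the balls $\{\|Q'-Q\|<\omega/8\}$ cover $\mathcal Q_j$. We call the corresponding triples $(Q,\delta,\omega)$ the \emph{models}.

Let $\e_0>0$ be small, depending on the models. For $1\le j\le m$ take a smooth Whitney partition of unity $\{\chi_c\}$ on $\mathcal H_j$, indexed by points $c\in\mathcal H_j$, with
\[
\supp\chi_c\subset\{T:\|T-c\|\le\e_0\|c\|+1\},\qquad\|\check\chi_c\|_1\lesssim1,
\]
and with $O(\log\lambda)$ indices satisfying $\|c\|\le\lambda$. A \emph{class} is a tuple $\bc=(c_1,\dots,c_m)$ of indices. We say that $(u,\xi)$ \emph{belongs to} $\bc$ if $u\in K$ and $T_j(u,\xi)\in\supp\chi_{c_j}$ for all $j$. We consider only nonempty classes. Only $O((\log\lambda)^m)$ of them have a member with $|\xi|\lesssim\lambda$. Put
\[
R(\rho):=\max\{1,\rho\|c_1\|,\dots,\rho^m\|c_m\|\}.
\]
By \eqref{type}, $R(1)\approx1+|\xi|$ for all members of $\bc$. Let $w_\bc$ be the largest dyadic $\rho\le1$ with $R(\rho)=1$. Then $w_\bc\gtrsim1/R(1)$.

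A scale $\rho$ is \emph{$j$-dominated} if
\[
\rho\le\e_0\qquad\text{and}\qquad\e_0\rho^j\|c_j\|\ge\max\{1,\ \rho^i\|c_i\|:i\ne j\}.
\]
The $j$-dominated scales form an interval. All but $O(\log(1/\e_0))$ of the dyadic scales in $[w_\bc,1]$ are dominated by some $j$.

Let $\rho$ be $j$-dominated and let $(u,\xi)$ belong to $\bc$. Since $\rho^{m+1}|\xi|\lesssim\rho R(\rho)$, Taylor's formula gives
\begin{equation}\label{taylor}
\sup_{v\in[-1,1]^r}\Big|\frac{\xi\cdot(\gamma(u+\rho v)-\gamma(u))}{R(\rho)}-\frac{c_j(v)}{\|c_j\|}\Big|\le C\e_0,
\end{equation}
with $C$ independent of $\e_0$. If $\e_0$ is small enough, $c_j/\|c_j\|$ must lie in one of the balls of the models. Otherwise a sequence of counterexamples with $\e_0\to0$ would converge, by \eqref{taylor}, to a tangent form outside these open balls. We fix such a model $(Q,\delta,\omega)$ for each $\bc$ and each $j$ that dominates some scale.

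For small $\e_0$ we obtain the following. If $\rho$ is $j$-dominated, $(u,\xi)$ belongs to $\bc$, and $u=b+\rho s$ with $s\in[0,1]^r$, then
\begin{equation}\label{approx}
\sup_{v\in[0,1]^r}\Big|\frac{\xi\cdot(\gamma(b+\rho v)-\gamma(u))}{R(\rho)}-Q(v-s)\Big|\le\frac\omega4.
\end{equation}

Finally we choose dyadic scales $1=\rho_0>\rho_1>\dots>\rho_J=w_\bc$. Inside each interval of $j$-dominated scales we take as many consecutive steps $\rho\to\delta\rho$ as fit, and call them \emph{regular}. All other steps have ratio $1/2$, and there are $O(1)$ of them, uniformly in $\bc$. In a regular step, $R(\delta\rho)=\delta^jR(\rho)$. Therefore
\begin{equation}\label{product}
\prod_{\text{regular steps from $\rho_0$ to $\rho_i$}}\Xi\ \lesssim\ \rho_i^{-r-\e}\Big(\frac{R(\rho_i)}{R(1)}\Big)^{1/q}.
\end{equation}

\subsection{The proof of Lemma \ref{stat}.}

Fix $\xi$ and $w$. For a class $\bc$ let $S_\bc$ be the set of $u$ such that $(u,\xi)$ belongs to $\bc$. Suppose that $S_\bc$ contains a point satisfying \eqref{statset}. Then $R(w)\approx\Lambda$, so $w>w_\bc$. Moreover, no scale $\rho\ge w$ is $1$-dominated if $\e_0$ is small, because $w\|c_1\|\le Cw^j\|c_j\|$ for some $j\ge2$ and some $C=C(m)$.

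Consider a regular step starting at a scale $\rho\ge w$, and a dyadic cube $B$ of side $\rho$. Apply \eqref{approx} to any two points of $S_\bc\cap B$. By (b), $S_\bc$ meets at most $\Xi$ of the subcubes of $B$ of side $\delta\rho$. In each of the other steps the number of cubes grows by a factor at most $2^r$.

Let $\rho_i$ be the smallest of our scales with $\rho_i\ge w$. Then $R(\rho_i)\lesssim\Lambda$ and $\rho_i\gtrsim1/\lambda$. By \eqref{product},
\[
|S_\bc|\lesssim\rho_i^{-\e}(\Lambda/\lambda)^{1/q}\lesssim\lambda^{-1/q+2\e}.
\]
Summing over $O((\log\lambda)^m)$ classes proves the lemma. \qed

\subsection{A weighted decoupling inequality.}

Let $g$ be bounded and compactly supported on $K\times\R^{n+1}$, and write $\|g\|$ for its $L^{q+1}$ norm. Fix a class $\bc$ with $R(1)\lesssim\lambda$. Define $G_u$ by
\[
\widehat{G_u}(\zeta):=\widehat{g_u}(\zeta)\,\widehat{\varphi_{u,\lambda}}(\zeta)\prod_{j=1}^m\chi_{c_j}(T_j(u,\xi)).
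\]
Each cutoff is the Fourier transform of a measure of bounded mass. So $\|G_u\|_{q+1}\lesssim\|g_u\|_{q+1}$. On the frequency space introduce the norm
\[
|\zeta|_u:=\max_{w_\bc\le\rho\le1}\frac1{R(\rho)}\sum_{j=0}^m\rho^j\|T_j(u,\zeta)\|,
\]
and let $\|y\|_u$ be the dual norm. The spectrum of $G_u$ lies in $\{|\zeta|_u\lesssim1\}$. Taking $\rho=1$ and $\rho=w_\bc$, we see that $|\zeta|\lesssim R(1)|\zeta|_u$ and $|P_\zeta(u)|\le|\zeta|_u$. By duality,
\begin{equation}\label{dual}
\|y\|_u\lesssim R(1)|y|,\qquad\|(\gamma(u),1)\|_u\le1.
\end{equation}

Let $B=b+\rho[0,1]^r$ be a dyadic cube meeting $K$, where $\rho$ is $j$-dominated. Let $\mathcal L_B\zeta$ be the orthogonal projection in $L^2([0,1]^r)$ of the function $v\mapsto P_\zeta(b+\rho v)/R(\rho)$ onto the space $\mathcal P$ of polynomials of degree at most $j$. This defines a linear map $\mathcal L_B:\R^{n+1}\to\mathcal P$. By Taylor's formula and \eqref{type}, $|\mathcal L_B\zeta|\le C_1|\zeta|_u$ for $u\in B\cap K$. Hence
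\begin{equation}\label{adj}
\|\mathcal L_B^*y\|_u\le C_1|y|\qquad(y\in\mathcal P,\ u\in B\cap K).
\end{equation}

Let $N=n+2$, and let $\omega_0$ be the minimum of $\omega/C_1$ over the models. Put
\[
e_u(z):=\sup_y|G_u(z-y)|(1+\omega_0\|y\|_u)^{-N}.
\]
By Lemma \ref{peetre},
\begin{equation}\label{eu}
|G_u|\le e_u,\qquad e_u(z+y)\le(1+\omega_0\|y\|_u)^Ne_u(z),\qquad\|e_u\|_{q+1}\lesssim\|g_u\|_{q+1}.
\end{equation}
For a set $B\subset\R^r$ define
\[
F_B:=\int_{B\cap K}G_u\,du,\qquad H_B:=\int_{B\cap K}e_u\,du,\qquad\mathcal J(B):=\int\frac{|F_B|^{2q}}{H_B^{q-1}}\,dz.
\]
If $H_B$ vanishes at one point, then $H_B\equiv F_B\equiv0$ by \eqref{eu}; such sets are omitted.

\begin{prop}\label{weighted}
We have $\mathcal J(K)\lesssim\lambda^{q\e}R(1)^{-1}\|g\|^{q+1}$.
\end{prop}

\begin{proof}
We shall use H\"older's inequality in the form
\begin{equation}\label{holder}
\Big(\sum_\theta a_\theta^{1/q}\Big)^q\le\Big(\sum_\theta H_\theta\Big)^{q-1}\sum_\theta\frac{a_\theta}{H_\theta^{q-1}}.
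\end{equation}
If $B$ is split into $k$ pieces $\theta$, then $H_B=\sum H_\theta$ and $|F_B|^2\le k\sum|F_\theta|^2$. So \eqref{holder} gives $\mathcal J(B)\le k^q\sum\mathcal J(\theta)$. We use this to split $K$ into unit cubes, and for the steps that are not regular.

Now consider a regular step, which splits $B=b+\rho[0,1]^r$ into cubes $\theta=b+\rho\theta'$ of side $\delta\rho$. Let $u=b+\rho s\in\theta\cap K$, and let $\zeta$ be in the spectrum of $G_u$. Then $|P_\zeta(u)|\le1\le\e_0R(\rho)$. By \eqref{approx}, $\mathcal L_B\zeta$ lies within $\omega/2$ of $\Phi(s)$.

Let $\psi_0\not\equiv0$ be a fixed Schwartz function on $\mathcal P$ with spectrum in $B(0,1/2)$, and put $\psi(y)=\psi_0(\omega y)$. For every $z$, the function $y\mapsto F_\theta(z+\mathcal L_B^*y)\psi(y)$ has spectrum within $\omega$ of $\Phi(\theta')$. Write $D=D([0,1]^r,\delta,\omega)$. By the definition of $D$ and \eqref{holder},
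\begin{equation}\label{localdec}
\int\frac{|F_B(z+\mathcal L_B^*y)\psi(y)|^{2q}}{H_B(z)^{q-1}}\,dy\le D^q\sum_\theta\int\frac{|F_\theta(z+\mathcal L_B^*y)\psi(y)|^{2q}}{H_\theta(z)^{q-1}}\,dy.
\end{equation}
By \eqref{adj} and \eqref{eu}, each of the weights $H_B$, $H_\theta$ changes by a factor at most $(1+\omega|y|)^N$ under translation by $\mathcal L_B^*y$. We integrate \eqref{localdec} in $z$ and obtain $\mathcal J(B)\le C_*D^q\sum_\theta\mathcal J(\theta)$, where
\begin{equation}\label{Cstar}
C_*:=\max_{1\le j\le m}\frac{\int|\psi_0(y)|^{2q}(1+|y|)^{N(q-1)}dy}{\int|\psi_0(y)|^{2q}(1+|y|)^{-N(q-1)}dy}.
\end{equation}
By (a), therefore, $\mathcal J(B)\le\Xi^q\sum_\theta\mathcal J(\theta)$.

Combining all the steps and using \eqref{product}, we get
\[
\mathcal J(K)\lesssim w_\bc^{-rq-q\e}R(1)^{-1}\sum_\Theta\mathcal J(\Theta),
\]
where $\Theta$ runs over the dyadic cubes of side $w_\bc$. Since $|F_\Theta|\le H_\Theta$, H\"older's inequality gives
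\[
\mathcal J(\Theta)\le\int H_\Theta^{q+1}\le w_\bc^{rq}\int_{\Theta\cap K}\|e_u\|_{q+1}^{q+1}du.
\]
The proposition follows from \eqref{eu} and $w_\bc\gtrsim1/\lambda$.
\end{proof}

\subsection{The proof of Theorem \ref{tube}.}

Let $\mathcal N$ be the least constant such that the left side of \eqref{tubeest} is at most $\mathcal N\|g\|$, for all $g$ and all admissible $\nu$. It is finite, by H\"older's inequality and $\sup_y\int\varphi_{u,\lambda}(z-y)\,d\nu(z)\lesssim\lambda^n$. By monotone convergence it suffices to test it on bounded $g$ of compact support.

Fix a class $\bc$, and write $F=F_K$, $H=H_K$, $R=R(1)$. The spectrum of $F$ lies in a ball of radius $O(R)$. So for every $M$,
\[
|F(z)|^{2q}\lesssim\int|F(y)|^{2q}R^{n+1}(1+R|z-y|)^{-M}dy.
\]
By \eqref{dual} and \eqref{eu}, $H(y)\lesssim(1+R|z-y|)^NH(z)$. Since $\nu$ is admissible, $\int R^{n+1}(1+R|z-y|)^{-n-1}d\nu(z)\lesssim R$. Thus Proposition \ref{weighted} yields
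\begin{equation}\label{first}
\int\frac{|F|^{2q}}{H^{q-1}}\,d\nu\lesssim R\,\mathcal J(K)\lesssim\lambda^{q\e}\|g\|^{q+1}.
\end{equation}

Next, $R\lesssim\lambda$. So \eqref{dual} shows that $\|y\|_u\lesssim1$ on the tube $\{|t|\le1,\ |x-t\gamma(u)|\le1/\lambda\}$. By \eqref{eu}, $e_u\lesssim e_u*\varphi_{u,\lambda}$. The weight $H$ is therefore controlled by the operator we are estimating:
\begin{equation}\label{second}
\|H\|_{L^{q+1}(\nu)}\lesssim\Big\|\int_Ke_u*\varphi_{u,\lambda}\,du\Big\|_{L^{q+1}(\nu)}\lesssim\mathcal N\|g\|.
\end{equation}
By H\"older's inequality,
\[
\int|F|^{q+1}d\nu\le\Big(\int\frac{|F|^{2q}}{H^{q-1}}\,d\nu\Big)^{\frac{q+1}{2q}}\Big(\int H^{q+1}d\nu\Big)^{\frac{q-1}{2q}}.
\]
With \eqref{first} and \eqref{second}, this gives
\[
\|F\|_{L^{q+1}(\nu)}\lesssim\lambda^{\e/2}\mathcal N^{\frac{q-1}{2q}}\|g\|.
\]
The function $\int_Kg_u*\varphi_{u,\lambda}\,du$ is the sum of these functions $F$ over $O((\log\lambda)^m)$ classes. Hence $\mathcal N\lesssim\lambda^\e\mathcal N^{(q-1)/(2q)}$. Since $\mathcal N$ is finite, $\mathcal N\lesssim\lambda^{2\e}$. As $\e>0$ is arbitrary, the theorem is proved. \qed

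\section{Appendix.}

The following is the standard hyperplane example; compare \cite{IS}.

\begin{prop}\label{nec}
Let $\eta\ge0$ and $\eta(s)>0$, and let $W$ be a subspace of codimension $k\ge1$. Suppose that $\ell$ is an affine function with $\ell(0)\ne0$, and that $|\ell(\gamma(u))|\le C\dist(u-s,W)^l$ near $s$, where $l\geq1$. Then $\M$ is unbounded on $L^p$ for $1<p\le l/k$. The same holds for the maximal operator in Theorem \ref{tdi}.
\end{prop}

\begin{proof}
Write $\ell(y)=\xi\cdot y+\ell(0)$. Since $\ell(\gamma(s))=0$, we have $\xi\ne0$. Let
\[
f(y)=|\xi\cdot y|^{-1/p}\big|\log|\xi\cdot y|\big|^{-1}
\]
on a small ball around the origin, and $f=0$ elsewhere. Then $f\in L^p$. For $x$ near $\gamma(s)$, the number $t=-\xi\cdot x/\ell(0)$ is near $1$, and $\xi\cdot(x-t\gamma(u))=-t\,\ell(\gamma(u))$. Integrating over $u$ near $s$, we obtain
\[
\M f(x)\gtrsim\int_0^c\frac{\rho^{k-1-l/p}}{\log(1/\rho)}\,d\rho=\infty
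\]
for all $x$ in a ball. For the dilations $\delta_t$ we argue in the same way using \eqref{change}, since $t^a$ covers a neighborhood of $1$.
\end{proof}

\end{document}
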